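\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{teo}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[lemma]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\hq}{/\!\!/}
\newcommand{\At}{\widetilde A}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Mob}{Mob}
\DeclareMathOperator{\Mark}{Mark}
\DeclareMathOperator{\Sep}{Sep}

\title{Spherical splitting and Nielsen realization\\ in dimension 3}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
An action of a finite group $G$ on a manifold $M$ determines a smooth
$M$-bundle over $BG$. We prove that if $M$ is any closed orientable
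$3$-manifold and $G$ has prime power order, then every smooth $M$-bundle
over $BG$ arises from an action, and that an orientation-preserving action
is determined up to conjugacy by its bundle. For these groups the only
obstruction to Nielsen realization in dimension $3$ is therefore the
homotopical one. We show that this fails for the cyclic group of order $12$.
We also answer a question of Bregman and Tshishiku: bundles over $BG$ split
along spheres when $G$ has prime power order, but not in general. Finally,
we prove that $B\Diff(M)$ is homotopically finite-dimensional precisely when
$M$ has no symmetries.
\vspace{4pt}

\noindent MSC (2020): 57M60 (primary), 57K30, 55R35, 57S05 (secondary).
\end{abstract}

\section*{Introduction}

The structure of a finite group action on a $3$-manifold is read from its
quotient orbifold. One splits the orbifold along spherical $2$-orbifolds,
as done by Petronio~\cite{Pe} and by Hog-Angeloni and Matveev~\cite{HM},
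and then geometrizes the pieces~\cite{BLP,DL}. These theorems take an
action as their input. They do not say when an action exists, and in
particular they leave open the \emph{Nielsen realization problem}: which
finite subgroups of $\pi_0\Diff(M)$ lift to $\Diff(M)$?

In dimension $3$ not all of them do~\cite{RS}. For irreducible $M$ the
problem is understood, through the work of Zieschang and
Zimmermann~\cite{ZZ,Z1}, geometrization, and the generalized Smale
conjecture. Much less is known for reducible $M$. Chen and
Tshishiku~\cite{CT} settled the case of groups of sphere twists, and
Bregman and Tshishiku~\cite{BT} recently obtained sphere decompositions
for finite groups of mapping classes.

There is a necessary condition that makes sense for every $M$. An action of
$G$ has a \emph{Borel bundle} $EG\times_GM\to BG$, so a realizable group
must be the monodromy of a smooth $M$-bundle over $BG$. Such a bundle is
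also called a homotopy coherent action (see~\cite[\S2]{Par}), and
Reinhold~\cite{Re} asked when it must be a Borel bundle. It need not be one
in dimension $4$, even for $G=\Z/2$~\cite{KPT,LS}, nor in high
dimensions~\cite{KR}. Our main result goes in the opposite direction.
Throughout, $M$ is a closed connected orientable $3$-manifold, and actions
are smooth but not necessarily effective.

\begin{teo}\label{main:teo}
Let $P$ be a finite group of prime power order.
\begin{enumerate}
\item Every smooth $M$-bundle over $BP$ is isomorphic to the Borel bundle
of an action of $P$ on $M$.
\item Two orientation-preserving actions of $P$ on $M$ with isomorphic
Borel bundles are conjugate. More precisely, the restriction of an
isomorphism to the fibre over the base point is isotopic to an equivariant
diffeomorphism.
\end{enumerate}
\end{teo}

Thus the Borel construction is a bijection from the conjugacy classes of
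orientation-preserving actions to the isomorphism classes of orientable
bundles. The first assertion gives at once:

\begin{cor}\label{nielsen:cor}
A subgroup $P<\pi_0\Diff(M)$ of prime power order lifts to $\Diff(M)$ if
and only if the map $BP\to B\pi_0\Diff(M)$ lifts up to homotopy to
$B\Diff(M)$.
\end{cor}

The assumption on the order cannot be dropped, even for cyclic groups.

\begin{teo}\label{twelve:teo}
For some $M$ there is a smooth $M$-bundle over $B(\Z/12)$ whose monodromy
is generated by a mapping class not homotopic to any periodic
diffeomorphism.
\end{teo}

Call \emph{system} a union $S\subset M$ of disjoint spheres, none bounding
a ball and no two parallel, such that cutting along $S$ and capping gives
irreducible manifolds. Bregman and Tshishiku~\cite[\S1.1]{BT} ask whether
the structure group of every $M$-bundle over $BG$, with $G$ finite, reduces
to the stabilizer $\Diff(M,S)$ of a system. This would be the spherical
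splitting theorem for coherent actions.

\begin{teo}\label{split:teo}
If $M\not\cong S^1\times S^2$ and $P$ has prime power order, then the
structure group of every smooth $M$-bundle over $BP$ reduces to
$\Diff(M,S)$ for some system $S$. On the other hand, there is a bundle over
$B(\Z/6)$ with fibre $(S^1\times S^2)\#(S^1\times S^2)$ that has no such
reduction.
\end{teo}

Boyd, Bregman and Steinebrunner~\cite{BBS1} proved Kontsevich's conjecture
that the moduli space of an orientable $3$-manifold relative to a non-empty
boundary is homotopically finite. For closed manifolds we determine exactly
when the moduli space has finite dimension.

\begin{teo}\label{dim:teo}
The space $B\Diff(M)$ has the homotopy type of a finite-dimensional complex
if and only if $M$ has no periodic diffeomorphism other than the identity.
\end{teo}

To explain the proof of Theorem~\ref{main:teo}, we list the steps that give
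existence when $M$ is irreducible, a case that follows from known results:
\begin{itemize}
\item[(a)] Reduce the structure group to a compact group of isometries.
\item[(b)] View the bundle as a homotopy fixed point of $P$ in a
finite-dimensional space. By the Sullivan conjecture, proved by Miller,
Carlsson and Lannes~\cite{Mi,Ca,La}, it deforms to a true fixed point, which
is an action. The outcome is the theorem of Dwyer and Zabrodsky~\cite{DZ}.
\end{itemize}
For reducible $M$ both steps break down:
\begin{itemize}
\item[($\neg$a)] There is no such compact group in general, since
$\pi_1\Diff(M)$ can have infinite rank~\cite{KM}. Nor can we start by
cutting the bundle along spheres, because Theorem~\ref{split:teo} will only
be available at the end.
\item[($\neg$b)] If $N$ is the disjoint union of the irreducible summands of
$M$, there is a splitting map $B\Diff^+(M)\to B\Diff^+(N)$, constructed
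in~\cite{BBS2} following ideas of C\'esar de S\'a--Rourke,
Hendriks--Laudenbach and Hatcher. For $N\neq\emptyset$ its fibre is
homotopically finite. But a homotopy type is not enough for (b): we need a
finite-dimensional space on which $P$ really acts, with fixed points that
are symmetric manifolds. For $N=\emptyset$ the fibre is not even
homotopically finite-dimensional.
\end{itemize}
We use the contractible space of systems of~\cite{BBS1}, and we borrow
from~\cite{BBS2} the idea of marking a system by an embedding into $N$. We
then replace marked systems by \emph{round structures}, in which all the
gluings are M\"obius maps. These depend on finitely many parameters, and
they are preserved exactly both by the isometries of $N$ and by the deletion
of a sphere. We remove their automorphisms by adding a family of frames
indexed by $P$. This last device imitates the use of the space $K^P/K$ for a
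Lie group $K$, as in~\cite{DW}.

\section{Bundles and tame spaces}\label{tame:section}

This section contains the homotopy theory we need. From now on $p$ is a
prime and $P$ is a finite $p$-group.

\paragraph{Conventions}
We work with compactly generated spaces, \emph{equivalence} means weak
homotopy equivalence, and $X\hq\G$ is the Borel construction of a
$\G$-space $X$. We often use that a section of a bundle over a CW complex
lifts up to homotopy through a fibrewise equivalence, relative to any
subcomplex on which a lift is given. We put $I=[0,1]$ and fix a base point
$e_0\in EP$.

\paragraph{Homotopy fixed points}
We quote the Sullivan conjecture in the following form~\cite{Ca}:
\emph{if $X$ is a finite-dimensional $P$-CW complex, then
$(X^P)^\wedge_p\to(X^\wedge_p)^{hP}$ is an equivalence}. Here
$X^\wedge_p$ is the Bousfield--Kan completion, and $X^{hP}$ is the space of
$P$-maps $EP\to X$. The next consequence is well known.

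\begin{lemma}\label{sullivan:lem}
Let $X$ be $P$-homotopy equivalent to a finite-dimensional $P$-CW complex.
\begin{enumerate}
\item Every $P$-map $EP\to X$ is $P$-homotopic to a constant.
\item If a $P$-map $EP\times I\to X$ is constant on each end, then its
restriction to $\{e_0\}\times I$ is homotopic, with fixed endpoints, to a
path in $X^P$.
\end{enumerate}
\end{lemma}

\begin{proof}
We can assume that $X$ is a connected finite-dimensional $P$-CW complex.
Lift the given map to the universal cover. There is a unique lift of the
action that makes the lifted map equivariant. So we can assume that $X$ is
simply connected, and it suffices to show that $\pi_0X^P\to\pi_0X^{hP}$ is
bijective.

The homotopy fibre of $X\to X^\wedge_p$ is connected and simple, with
uniquely $p$-divisible homotopy groups~\cite[Ch.~VI]{BK}. The cohomology of
$P$ with such coefficients vanishes in positive degrees. By obstruction
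theory the homotopy fibres of $X^{hP}\to(X^\wedge_p)^{hP}$ are non-empty
and connected. Since completion does not change $\pi_0$, the quoted theorem
gives the conclusion.
\end{proof}

\paragraph{Structures on bundles}
Let $\G$ be a topological group, acting on principal bundles from the left.
If $A$ is a principal $\G$-bundle over $BP$ or $BP\times I$, its pull-back
$\At$ to $EP$ or $EP\times I$ is a $(\G\times P)$-space. The Borel bundle
$A_\rho$ of a homomorphism $\rho:P\to\G$ is given by
$$\At_\rho=EP\times\G,\qquad
(\gamma,g)\cdot(e,\delta)=\big(ge,\gamma\delta\rho(g)^{-1}\big).$$
A \emph{concordance} from $\rho_0$ to $\rho_1$ is a bundle $A$ over
$BP\times I$ with ends $A_{\rho_0}$ and $A_{\rho_1}$. An element
$\gamma\in\G$ is a \emph{transport} of $A$ if $\{e_0\}\times I$ lifts to a
path in $\At$ from $(e_0,1)$ to $(e_0,\gamma)$.

Let $W$ be a $(\G\times P)$-space. A \emph{$W$-structure} on $A$ is a
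$(\G\times P)$-map $\At\to W$, that is, a section of the associated bundle
with fibre $W$. A point $w\in W$ is \emph{$\rho$-fixed} if
$(\rho(g),g)w=w$ for all $g\in P$. It then defines the $W$-structure
$(e,\delta)\mapsto\delta w$ on $A_\rho$.

For a $\G$-space $F$, let $F^{\times P}$ be the space of maps $P\to F$,
with $\G$ acting diagonally and $P$ acting by $(gv)(k)=v(g^{-1}k)$. We call
$W$ \emph{tame} if there is a non-empty $\G$-space $F$ such that, setting
$$Y=W\times F^{\times P},\qquad X=Y/\G,$$
the map $Y\to X$ is a principal $\G$-bundle and $X$ is $P$-homotopy
equivalent to a finite-dimensional $P$-CW complex.

\begin{prop}\label{tame:prop}
Let $W$ be tame.
\begin{enumerate}
\item A bundle over $BP$ admitting a $W$-structure is isomorphic to some
$A_\rho$.
\item Let $A$ be a concordance from $\rho_0$ to $\rho_1$ with transport
$\gamma$. Suppose that $A$ has a $W$-structure defined on its ends by a
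$\rho_0$-fixed and a $\rho_1$-fixed point. Then $\rho_0$ is joined to
$\gamma\rho_1\gamma^{-1}$ by a path of homomorphisms $P\to\G$.
\end{enumerate}
\end{prop}

\begin{proof}
Since $\G$ acts freely on $Y$, a point $y\in Y$ lying over $X^P$ is
$\rho_y$-fixed for a unique homomorphism $\rho_y$, and $\rho_y$ depends
continuously on $y$.

(1) As $EP$ is contractible, $\At$ is a trivial $\G$-bundle, so there is a
$\G$-map $u:\At\to F$. The formula $U(a)(k)=u(k^{-1}a)$ defines a
$(\G\times P)$-map $U:\At\to F^{\times P}$. Together with the $W$-structure
it gives a $Y$-structure, which exhibits $\At$ as the pull-back of $Y$ under
a $P$-map $EP\to X$. By Lemma~\ref{sullivan:lem} this map is $P$-homotopic
to a constant $x\in X^P$. Hence $A\cong A_{\rho_y}$ for any $y$ over $x$.

(2) Now the $\G$-maps $u:\At\to F$ correspond to maps $EP\times I\to F$.
Every map $EP\to F$ is null-homotopic, so we can choose $u$ of the form
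$(e,\delta)\mapsto\delta v_i$ on the $i$-th end, for suitable
$v_0,v_1\in F$. On that end $U$ is defined by the $\rho_i$-fixed point
$k\mapsto\rho_i(k)v_i$. We get a $Y$-structure defined on the ends by
$\rho_i$-fixed points $y_i$. It takes the path defining $\gamma$ to a path
from $y_0$ to $\gamma y_1$. By Lemma~\ref{sullivan:lem} and homotopy
lifting, these two points are also joined by a path $y(t)$ lying over
$X^P$. Then $\rho_{y(t)}$ is the desired path.
\end{proof}

A path of actions of a finite group on a closed manifold has its ends
conjugate by a diffeomorphism isotopic to the identity~\cite{Pal}. Moreover
the mapping cylinder of an isomorphism of Borel bundles is a concordance.
So for $\G=\Diff(M)$ the conclusion of Proposition~\ref{tame:prop}(2) gives
that of Theorem~\ref{main:teo}(2).

\begin{cor}[Dwyer--Zabrodsky]\label{DZ:cor}
Let $K$ be a compact Lie group. Every principal $K$-bundle over $BP$ is a
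Borel bundle, and every isomorphism $A_{\rho_0}\to A_{\rho_1}$ is homotopic
to one induced by a conjugating element of $K$.
\end{cor}

\begin{proof}
A point is tame, with $F=K$. An isomorphism is a $P$-map $EP\to K$, where
$g$ acts by $k\mapsto\rho_0(g)k\rho_1(g)^{-1}$, so
Lemma~\ref{sullivan:lem} applies.
\end{proof}

\section{The prime case}\label{prime:section}

Here we deduce Theorem~\ref{main:teo} for prime manifolds from known
results, in the form required later.

\paragraph{Results we quote}
Let $N$ be a closed connected orientable irreducible $3$-manifold. Besides
geometrization we use the following facts.
\begin{itemize}
\item[(Q1)] $\Diff(D^3\ {\rm rel}\ \partial)$ is contractible, and
$O(3)\to\Diff(D^3)$ and $O(4)\to\Diff(S^3)$ are equivalences~\cite{H2}.
\item[(Q2)] If $N$ is not Haken, $\Isom(N)\to\Diff(N)$ is an equivalence
for some geometric metric. If $N$ is aspherical, the map from $\Diff(N)$ to
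the space of self-homotopy equivalences is an equivalence, and so is
$\Isom_0(N)\to\Diff_0(N)$ for any geometric metric. This combines work of
Waldhausen, Hatcher, Ivanov, Gabai, McCullough--Soma, Bamler--Kleiner and
others; see~\cite[\S4]{BBS1} for the references.
\item[(Q3)] If $N$ is geometric, every finite group action on $N$ preserves
a geometric metric, and in the spherical case it is conjugate into the
isometry group of any given round metric. Otherwise an orientation-preserving
action preserves a family of JSJ tori, and a hyperbolic metric or a Seifert
fibration on the pieces. Finite group actions on $T^2\times I$ are product
actions. See~\cite{MS,BLP,DL}.
\item[(Q4)] If $N$ is Haken, every finite subgroup of $\pi_0\Diff(N)$ is
the image of a finite subgroup of $\Diff(N)$~\cite{ZZ,Z1}.
\item[(Q5)] A finite group acting on $M$ preserves a union of disjoint
spheres whose capped complementary pieces are irreducible~\cite{MY}.
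\end{itemize}

\paragraph{Irreducible manifolds}
In the next lemma and in Proposition~\ref{irred:prop}, $N$ is a finite
disjoint union of manifolds as above. We write $\N=\Diff(N)$, and we denote
by $\N_\Phi$ the preimage in $\N$ of a subgroup $\Phi<\pi_0\N$.

\begin{lemma}\label{compact:lem}
If $\Phi$ is finite, there is a compact Lie subgroup $K<\N_\Phi$ whose
inclusion is an equivalence.
\end{lemma}

\begin{proof}
Let $N$ be connected. By (Q2) we can assume it is Haken. Let $\Phi'$ be a
finite group given by (Q4). If $\pi_1N$ has trivial centre, then
$\Diff_0(N)$ is contractible and $\Phi'\cong\Phi$ by Borel's theorem on
aspherical manifolds, so we take $K=\Phi'$. Otherwise $N$ is Seifert, and
$\Phi'$ preserves a geometric metric. The isometries homotopic to the
identity form the torus $\Isom_0(N)$, and we take $K=\Phi'\cdot\Isom_0(N)$.

In general, use elements of $\N_\Phi$ to identify the components in each
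$\Phi$-orbit with a chosen one. Let $K_j$ be the compact group associated
with the stabilizer in $\Phi$ of the $j$-th chosen component. Then $\Phi$
lies in the group of components of a product of wreath products
$K_j\wr\mathfrak S_{n_j}$, and we take its preimage there.
\end{proof}

The following rigidity property is known (compare~\cite{Z2,Ta}), and we
recall how it follows from (Q3).

\begin{lemma}\label{rigid:lem}
Let $N$ be connected and aspherical. Let $\Gamma$ contain $\pi=\pi_1N$ as a
normal subgroup of finite index. Suppose that $\Gamma$ acts, preserving
orientation, on two copies $U_0,U_1$ of the universal cover of $N$, with
$\pi$ acting as the deck group on each. Then there is a
$\Gamma$-equivariant diffeomorphism $U_0\to U_1$.
\end{lemma}

\begin{proof}
For hyperbolic and flat $N$ use (Q3) and the theorems of Mostow and
Bieberbach. For the other Seifert manifolds, $\Gamma$ preserves a fibration
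of $U_i$ by lines, and the fibre subgroup $C\cong\Z$ is the same for
$i=0,1$. The two actions of $\Gamma/C$ on the base $B$ are conjugate, by
the classification of $2$-orbifolds. So both actions have the form
$\gamma(b,t)=(\gamma b,\pm t+c^i_\gamma(b))$ on $B\times\R$, with the same
signs and with $C$ acting by integer translations. The difference $c^0-c^1$
is a cocycle of $\Gamma/C$ with values in $C^\infty(B)$. The action on $B$
is proper, so a partition of unity shows that it is a coboundary, and this
gives the conjugacy.

If $N$ is not geometric, cut $U_i$ along the lifted boundary of an
invariant tubular neighbourhood of the JSJ tori. The dual trees are
canonically determined by $\pi$, so they agree as $\Gamma$-trees. If $N$ is
a Sol manifold, $U_i$ is invariantly fibred by planes over a line and the
two actions on the line are conjugate; we cut along the planes over
corresponding generic orbits. In both cases $\Gamma$ acts on the tree
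without inversions. Corresponding pieces are equivariantly diffeomorphic
for their stabilizer, in a way that matches corresponding boundary planes.
For hyperbolic pieces this is Mostow--Prasad rigidity, for pieces
$\R^2\times I$ it holds because the action is a product, and for the other
Seifert pieces the argument above applies. Choose such a diffeomorphism for
one piece in each orbit and translate it by $\Gamma$. Along a cutting plane
the maps on the two sides differ by a diffeomorphism commuting with a plane
crystallographic group. This is equivariantly isotopic to the identity, so
the maps can be matched in collars.
\end{proof}

\begin{prop}\label{irred:prop}
Every smooth $N$-bundle over $BP$ is a Borel bundle. Given two actions in
which the stabilizer of each component preserves its orientation, every
isomorphism of their Borel bundles is homotopic, through isomorphisms, to
one induced by an equivariant diffeomorphism.
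\end{prop}

\begin{proof}
The monodromy is finite, so the first assertion follows from
Lemma~\ref{compact:lem} and Corollary~\ref{DZ:cor}. For the second, note
that a component of the total space is a bundle with connected fibre over
$EP/Q$, for some $Q<P$. Inducing from $Q$ to $P$, we can assume that $N$ is
connected. If it is spherical, use (Q2), (Q3) and Corollary~\ref{DZ:cor}.

Otherwise the total spaces are aspherical. An isomorphism $\theta$
identifies their fundamental groups as extensions of $P$. By
Lemma~\ref{rigid:lem} this identification is induced by an equivariant
diffeomorphism, which defines an isomorphism $\theta'$. By asphericity
$\theta$ and $\theta'$ are fibrewise homotopic, and by (Q2) they are then
homotopic through isomorphisms.
\end{proof}

\paragraph{Capping an action}
A finite group action on a $3$-manifold bounded by spheres extends to the
capped manifold, linearly on the caps. Given any invariant metric,
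uniqueness of equivariant tubular neighbourhoods provides an equivariant
isotopy taking the caps to small metric balls about their centres. Apply
this to $S^2\times I$, with an invariant round metric on $S^3$. The
complement of two round balls is conformally a cylinder, so \emph{every
finite group action on $S^2\times I$ is conjugate into $O(3)\times O(1)$}.

\begin{prop}\label{s1s2:prop}
Theorem~\ref{main:teo} holds for $M=S^1\times S^2$.
\end{prop}

\begin{proof}
Let $\G$ be the group of the maps
$(\theta,x)\mapsto(\alpha\theta,\beta(\theta)x)$, with $\alpha\in O(2)$ and
$\beta:S^1\to O(3)$ smooth. Its inclusion in $\Diff(M)$ is an
equivalence~\cite{H1}. Every finite group action is conjugate into $\G$.
Indeed, by (Q5) there is a non-empty invariant family of essential spheres,
and after doubling each of them no element exchanges the two sides of a
sphere. The pieces are copies of $S^2\times I$ with orthogonal actions, and
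the gluing maps are equivariantly isotopic to
isometries~\cite[\S2.2]{DL}.

Let $W$ be the affine space of orthogonal connections on $S^1\times\R^3$,
with trivial action of $P$. Let $F\cong O(2)\times O(3)$ consist of the
unit tangent vectors of $S^1$ together with an orthonormal frame of $\R^3$.
Then $\G$ is transitive on $F$, and its stabilizer is the based gauge
group. Holonomy shows that $W\times F$ is a principal $\G$-bundle over
$SO(3)$. Hence $W\times F^{\times P}$ is a principal $\G$-bundle over a
compact smooth $P$-manifold, and $W$ is tame. Since $W$ is contractible,
$W$-structures exist and extend from subcomplexes. By averaging, $W$ has a
$\rho$-fixed point for every $\rho$. So Proposition~\ref{tame:prop} applies.
\end{proof}

\section{Existence of an action}\label{existence:section}

In this section and the next, $M$ is not prime and $\G=\Diff(M)$. We denote
by $N$ the disjoint union, possibly empty, of the irreducible summands of
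$M$ other than $S^3$, and we put $\N=\Diff(N)$. We will construct a tame
space and deduce Theorem~\ref{main:teo}(1).

\paragraph{The space of systems}
For a system $S$, let $M|S$ be the compact manifold obtained by cutting
along $S$. We call a component of $M|S$ \emph{thin} if it is simply
connected, and \emph{thick} otherwise. The capped thick pieces form a copy
of $N$, and a thin piece is a $3$-sphere with at least three holes.
Conversely, any union of spheres with such pieces is a system. The dual
graph shows that the number of spheres in a system is bounded.

Let $\Sep_k$ be the space of chains of systems
$S_0\subsetneq\dots\subsetneq S_k$, with the $C^\infty$ topology. These
spaces form a semi-simplicial $\G$-space with finitely many non-empty
levels. We use the theorem of~\cite[\S3]{BBS1} that \emph{its realization
is contractible}. By the isotopy extension theorem of Palais and Cerf, the
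orbits of $\G$ in $\Sep_k$ are open and the orbit maps have local sections.
So every $\G$-map to $\Sep_k$ is a fibre bundle. We also recall that a
levelwise equivalence of semi-simplicial spaces induces an equivalence of
realizations.

\paragraph{Markings}
A \emph{marking} of $S$ is an embedding into $N$ of the union of the thick
pieces, whose image is the complement of the interiors of some disjoint
balls. Let $\Mark(S)$ be the space of markings.

\begin{lemma}\label{mark:lem}
Every orbit map $\N\to\Mark(S)$ is an equivalence.
\end{lemma}

\begin{proof}
Every diffeomorphism of $S^2$ extends to $D^3$, so the map is onto. By
isotopy extension it is a fibre bundle, and its fibre is contractible by
(Q1).
\end{proof}

If $S\subset S'$, each thick piece of $S$ contains exactly one thick piece
of $S'$. So there is a restriction map $\Mark(S)\to\Mark(S')$, which is an
equivalence by the lemma. Let $Z_k$ be the space of chains in $\Sep_k$
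together with a marking of $S_0$. Using restriction for the face that omits
$S_0$, we get a semi-simplicial $(\G\times\N)$-space. Let $Z$ be its
realization.

A \emph{splitting} of a principal $\G$-bundle $A\to B$ consists of a
principal $\N$-bundle $C\to B$ and a $(\G\times\N)$-map $A\times_BC\to Z$.

\begin{lemma}\label{splitting:lem}
If $B$ is a CW complex, every splitting of $A$ over a subcomplex, possibly
empty, extends over $B$.
\end{lemma}

\begin{proof}
By Lemma~\ref{mark:lem} the bundle $Z_k\hq\N\to\Sep_k$ has weakly
contractible fibres. Hence $Z\hq\N$ is weakly contractible. A section of
the bundle associated with $A$ with fibre $Z\hq\N$ is the same as a
splitting together with a classifying map for $C$, and such sections
extend.
\end{proof}

If $B=BP$ and $C=A_\sigma$ for some $\sigma:P\to\N$, a splitting is the
same as a $Z$-structure on $A$, where $P$ acts on $Z$ through $\sigma$.
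The same holds for $B=BP\times I$ and $C=A_\sigma\times I$.

\paragraph{Round structures}
Fix a Riemannian metric $h$ on $N$ and a positive $\varepsilon$ smaller
than its injectivity radius. A \emph{round ball in $N$} is a pair $(x,B)$,
where $x\in N$ and $B$ is a closed Euclidean ball contained in the open
$\varepsilon$-ball of $T_xN$. We identify $B$ with $\exp_x(B)$, but the
point $x$ is part of the data. We do not require $B$ to be centred at $0$.
Round balls in $S^3$ have the usual meaning, and $\Mob(S^3)$ is the full
conformal group.

A \emph{gluing datum} $d$ consists of the following:
\begin{itemize}
\item Disjoint round balls $B_1,\dots,B_{2m}$ in the disjoint union of $N$
and of $r$ numbered copies of $S^3$, with at least three balls in each copy.
\item Conformal diffeomorphisms $\partial B_{2j-1}\to\partial B_{2j}$, for
$j=1,\dots,m$.
\end{itemize}
Remove the interiors of the balls and glue, obtaining a closed manifold
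$M_d$. Each gluing map extends to a unique M\"obius map taking the outside
of $B_{2j-1}$ to the inside of $B_{2j}$, where for a ball in $N$ we work in
$T_xN\cup\{\infty\}$. These extensions define the smooth structure of
$M_d$.

Let $\D$ be the space of data with $M_d\cong M$. The glued spheres form a
system in $M_d$, so only finitely many pairs $(r,m)$ occur. We treat them
one at a time and omit them from the notation. Then $\D$ is a
finite-dimensional manifold, and the $M_d$ form a smooth bundle over it.
The Lie group
$$L=\big(\Mob(S^3)\wr\mathfrak S_r\big)\times\big(\Z/2\wr\mathfrak S_m\big)$$
acts on this bundle, by moving the copies of $S^3$ and renumbering the
balls. So does $\Isom(N,h)$, and the two actions commute.

\begin{lemma}\label{proper:lem}
The group $L\times\Isom(N,h)$ acts properly on $\D$, and the stabilizer of
$d$ acts effectively on $M_d$.
\end{lemma}

\begin{proof}
Two disjoint round balls in $S^3=\partial\mathbb H^4$ determine a point of
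$\mathbb H^4$, namely the midpoint of the common perpendicular of the
corresponding hyperplanes. Since $\Mob(S^3)$ acts properly on
$\mathbb H^4$, the first assertion follows. The second holds because an
isometry or a M\"obius map of a connected manifold is determined by its
restriction to an open set.
\end{proof}

A \emph{round structure} on $M$ is an $L$-orbit $w$ of pairs $(d,f)$, with
$d\in\D$ and $f:M\to M_d$ a diffeomorphism. Let $W_0$ be the space of round
structures. It has commuting actions of $\G$ and $\Isom(N,h)$. Pulling back
the glued spheres gives a system $S(w)$, and $f$ restricts to a marking of
it.

\paragraph{Deleting spheres}
Let $S\subset S(w)$ be a system and let $\Sigma$ be a sphere of $S(w)$ not
in $S$. Since the capped pieces of $S$ are irreducible, the two sides of
$\Sigma$ lie in different pieces of $S(w)$, and at least one of them is
thin. Let this one be the complement in a copy of $S^3$ of round balls
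$B'_0,\dots,B'_l$, where $\Sigma=\partial B'_0$ is glued to $\partial B$.
The M\"obius extension of the gluing map takes $B'_1,\dots,B'_l$ to round
balls in the interior of $B$. Discard the copy of $S^3$, and replace $B$ by
these balls, with the transported gluing maps. If $B$ is a ball $(x,B)$ in
$N$, the new balls keep the same point $x$.

The new datum defines the same smooth manifold, so we have a round
structure with system $S(w)\setminus\Sigma$. If both sides are thin, the
two possible results differ by an element of $L$. Deleting all the spheres
not in $S$ we get a round structure $w|S$. It does not depend on the order
of the deletions, since the same M\"obius maps are composed in each case.
It depends continuously and equivariantly on $w$, and its marking restricts
to that of $w$.

Let $W_k$ be the space of round structures $w$ together with a chain
$S_0\subsetneq\dots\subsetneq S_k=S(w)$. It is a finite covering of a union
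of components of $W_0$. Letting the face that omits $S_k$ replace $w$ by
$w|S_{k-1}$, we get a semi-simplicial space, whose realization we call $W$.
Taking the marking of $w|S_0$ defines a $(\G\times\Isom(N,h))$-map
$W\to Z$.

\begin{prop}\label{round:prop}
The map $W\to Z$ is an equivalence.
\end{prop}

\begin{proof}
Let $R(S)$ be the space of round structures with system $S$. The bundles
$W_k\to\Sep_k$ and $Z_k\to\Sep_k$ have fibres $R(S_k)$ and $\Mark(S_0)$.
Since $\Mark(S_0)\to\Mark(S_k)$ is an equivalence, it suffices to prove
that $R(S)\to\Mark(S)$ is one for every $S$.

Let $N'$ be the disjoint union of $N$ and of one copy of $S^3$ for each
thin piece, and let $H$ be the product of the M\"obius groups of these
copies. We define $H$-spaces and $H$-maps
$R_3\to R_2\to R_1\to R_0$ as follows:
\begin{itemize}
\item $R_0$ consists of the embeddings $M|S\to N'$ that are markings on the
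thick pieces and send each thin piece into its own copy of $S^3$.
\item $R_1$ consists of these embeddings together with a presentation of
each complementary ball as a round ball.
\item $R_2\subset R_1$ is defined by requiring that the two sides of each
sphere of $S$ induce the same conformal structure on it. A point of $R_2$
gives a datum $d$ and a homeomorphism $M\to M_d$ which is a diffeomorphism
on each piece.
\item $R_3\subset R_2$ is defined by requiring that this homeomorphism be a
diffeomorphism.
\end{itemize}
The group $H$ acts freely and with local slices on all these spaces, and
$R(S)=R_3/H$. By the proof of Lemma~\ref{mark:lem}, the space of embeddings
of a thin piece into $S^3$ is equivalent, through an orbit map, to
$\Diff(S^3)$, and hence by (Q1) to $\Mob(S^3)$. So $R_0/H\to\Mark(S)$ is an
equivalence. We are left to show that the three maps above are
equivalences.

The map $R_1\to R_0$ is the pull-back, along a fibre bundle, of the map
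from configurations of round balls to configurations of smooth balls in
$N'$. Parametrize the round balls, with structure group $O(3)$, and the
smooth ones, with structure group $\Diff(D^3)$. By shrinking the balls, both
parametrized spaces are equivalent to the framed configuration space of the
centres. The additional point $x$ does not affect this, because for a given
centre it ranges over an open $\varepsilon$-ball. By (Q1) the
unparametrized spaces are equivalent as well.

Let $\mathcal C$ be the space of conformal structures on $S$, which is
contractible. The two sides of $S$ give a map
$R_1\to\mathcal C\times\mathcal C$. It is equivariant under
$\Diff_0(M|S)$, which acts on the target transitively and with local
sections, by uniformization with parameters and isotopy extension. So the
map is a fibre bundle. As $R_2$ is the preimage of the diagonal,
$R_2\to R_1$ is an equivalence.

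Finally, $R_3\to R_2$ is an equivalence by the uniqueness of collars with
parameters. Namely, a compact family of homeomorphisms that are
diffeomorphisms on the pieces can be straightened along $S$, by an isotopy
of $M|S$ fixed on the boundary, so that the members that are already smooth
remain smooth.
\end{proof}

\begin{prop}\label{Wtame:prop}
If $P$ acts on $(N,h)$ by isometries, then $W$ is tame.
\end{prop}

\begin{proof}
Let $F$ be the bundle of linear frames of $M$. The quotient
$X_0=(W_0\times F^{\times P})/\G$ is the space of data $d$ together with a
$P$-indexed family of frames of $M_d$, modulo $L$. By
Lemma~\ref{proper:lem} the stabilizer of $d$ in $L$ is a compact group
acting effectively on the connected manifold $M_d$, so it acts freely on
frames. Thus $X_0$ is the quotient of a finite-dimensional manifold by a
free and proper action, and it is a smooth $P$-manifold. The $M_d$ descend
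to a smooth $M$-bundle over $X_0$, whose principal $\G$-bundle is
$W_0\times F^{\times P}$. Passing to finite coverings, the same holds for
$X_k=(W_k\times F^{\times P})/\G$.

The space $X=(W\times F^{\times P})/\G$ is obtained by attaching the
finitely many spaces $\Delta^k\times X_k$ along $P$-maps defined on
$\partial\Delta^k\times X_k$. Smooth $P$-manifolds are $P$-CW complexes, so
$X$ is $P$-homotopy equivalent to a finite-dimensional $P$-CW complex. The
attaching maps are covered by maps of principal bundles, and local
trivializations extend over collars of the $\partial\Delta^k$. Hence
$W\times F^{\times P}\to X$ is a principal bundle.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:teo}(1)]
The prime case was treated in Section~\ref{prime:section}. Otherwise, let
$A$ be a principal $\G$-bundle over $BP$. By Lemma~\ref{splitting:lem} it
has a splitting, and by Proposition~\ref{irred:prop} we can take
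$C=A_\sigma$ for an action $\sigma$ on $N$. So $A$ has a $Z$-structure.
Construct $W$ from a $\sigma$-invariant metric. By
Proposition~\ref{round:prop} the bundle $A$ has a $W$-structure, and
Propositions~\ref{Wtame:prop} and~\ref{tame:prop} show that it is a Borel
bundle.
\end{proof}

\begin{rem}\label{relative:rem}
The same proof works with $\Diff(M,S)$, $\Mark(S)$ and $R(S)$ in place of
$\G$, $Z$ and $W$. Indeed $\Mark(S)\hq\N$ is weakly contractible, and
$(R(S)\times F^{\times P})/\Diff(M,S)$ is a union of components of $X_0$.
So every principal $\Diff(M,S)$-bundle over $BP$ is the Borel bundle of an
action preserving $S$.
\end{rem}

\section{Uniqueness of the action}\label{uniqueness:section}

To apply the second part of Proposition~\ref{tame:prop} we must show that
every action preserves a round structure. We keep the notation of the
previous section.

\paragraph{Invariant systems and structures}
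The first step is the spherical splitting of the quotient orbifold, seen in
$M$.

\begin{lemma}\label{invariant:lem}
Every finite group action on $M$ preserves a system.
\end{lemma}

\begin{proof}
Take the spheres given by (Q5) and discard those that bound balls. The
capped pieces remain irreducible. Since $M\not\cong S^1\times S^2$, the
pieces diffeomorphic to $S^2\times I$ fit together into disjoint embedded
copies of $S^2\times I$, which the group permutes. The stabilizer of each
copy acts orthogonally, so it preserves a middle sphere. Replacing
equivariantly all the spheres in each copy by this one, we get a system.
\end{proof}

\begin{lemma}\label{fixed:lem}
Let $\rho$ be an action of $P$ on $M$. There exist an action $\sigma$ on
$N$ and a point $z\in Z_0$, which is $\rho$-fixed when $P$ acts through
$\sigma$, with the following property. For every $\sigma$-invariant metric
$h$, the point $z$ is joined through $\rho$-fixed points to the image of a
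$\rho$-fixed point of $W_0$.
\end{lemma}

\begin{proof}
Cut along an invariant system $S$ and cap. Identify the capped thick pieces
with $N$, which defines $\sigma$ and $z$. By (Q3) we can identify the capped
thin pieces with copies of $S^3$ so that the action on their union is
isometric. We now have an equivariant embedding $M|S\to N'$. We move it into
$R_3$ by three equivariant isotopies.

First, an isotopy of $N'$ takes the caps to small metric balls about their
centres, and these are round balls in an invariant way. Second, choose an
invariant conformal structure on $S$. Its pull-back to $\partial(M|S)$ is
joined to the structure induced by the embedding by a path of invariant
structures. This path is induced by an equivariant isotopy, by
uniformization with parameters and because nearby homomorphisms from a
finite group to $\Mob(S^2)$ are conjugate. Extending the isotopy over an
invariant collar, we reach $R_2$. Third, uniqueness of equivariant collars
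makes the map $M\to M_d$ smooth.

The action of $P$ on the copies of $S^3$ and on the set of balls is through
$L$. So the resulting round structure is $\rho$-fixed.
\end{proof}

\paragraph{Conclusion}
We can now compare two actions without comparing their invariant systems.

\begin{proof}[Proof of Theorem~\ref{main:teo}(2)]
Again we can assume that $M$ is not prime. Let $A$ be a concordance between
orientation-preserving actions $\rho_0$ and $\rho_1$, and let
$(\sigma_i,z_i)$ be given by Lemma~\ref{fixed:lem}. These pairs define a
splitting of the ends of $A$, which extends over $BP\times I$ by
Lemma~\ref{splitting:lem}. Its $\N$-bundle $C$ is a concordance from
$\sigma_0$ to $\sigma_1$.

For $\nu\in\N$, the pair $(\nu\sigma_1\nu^{-1},\nu z_1)$ also satisfies
Lemma~\ref{fixed:lem}, and it defines a splitting isomorphic to that of
$(\sigma_1,z_1)$. By Proposition~\ref{irred:prop}, after such a replacement
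we have $\sigma_0=\sigma_1=\sigma$, and $C\cong A_\sigma\times I$ relative
to both ends. So $A$ has a $Z$-structure defined on the ends by $z_0$ and
$z_1$.

Construct $W$ from a $\sigma$-invariant metric. Attach collars to the ends
of $A$, carrying the paths of Lemma~\ref{fixed:lem}. This does not change
the transport, and now the $Z$-structure comes on each end from a
$\rho_i$-fixed point of $W$. By Proposition~\ref{round:prop} these
$W$-structures on the ends extend over $A$. We conclude by
Propositions~\ref{Wtame:prop} and~\ref{tame:prop}(2).
\end{proof}

Theorem~\ref{main:teo}(1) and Lemma~\ref{invariant:lem} give the first
assertion of Theorem~\ref{split:teo}. For irreducible $M$ one takes the
empty system.

\section{Groups whose order is not a prime power}\label{examples:section}

Both our examples rest on the following observation. If $m$ and $n$ are
coprime, the inclusion of $B(\Z/m)\vee B(\Z/n)$ into
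$B(\Z/m)\times B(\Z/n)=B(\Z/mn)$ is an isomorphism in integral homology. By
obstruction theory, \emph{a map from the wedge to a simply connected space
extends to $B(\Z/mn)$, uniquely up to homotopy}. So different primes can be
treated independently in a bundle, while they cannot in an action.

\paragraph{A mapping class of order 12}
We use a connected sum along axes whose rotation angles match one prime at
a time.

\begin{proof}[Proof of Theorem~\ref{twelve:teo}]
Let $Q$ be the $12$-fold cyclic cover of $S^3$ branched over the
figure-eight knot, which is hyperbolic. Let $\tau$ be the deck
transformation rotating by $\pi/6$ about the branch circle. This circle is
the whole fixed set of $\tau$ and of $\tau^5$.

For $k=1,5$, let $E_k\to B(\Z/12)$ be the Borel bundle of the action in
which the generator acts as $\tau^k$. A fixed point gives a section, whose
normal bundle $V_k$ is associated with the rotation of $\R^3$ by $k\pi/6$.
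Since $5\equiv1\pmod4$ and $5\equiv-1\pmod3$, the two representations are
conjugate in $SO(3)$ on $\Z/4$ and also on $\Z/3$. As $BSO(3)$ is simply
connected, $V_1\cong V_5$. We can therefore form the fibrewise connected
sum of $E_1$ and $E_5$, with fibre $M=Q\#Q$. The monodromy $f$ of the
generator preserves orientation, and it acts on the two free factors of
$\pi_1M$, up to conjugacy, as $\tau$ and $\tau^5$.

Suppose that $g$ is periodic and homotopic to $f$. By
Lemma~\ref{invariant:lem} it preserves a system, and a system in $Q\#Q$ is
a single sphere. Since $g$ preserves the conjugacy class of each free
factor, it preserves both sides. So it acts on the sphere as a rotation, of
some angle $\theta\in[0,\pi]$. Capping gives two periodic maps, each having
a fixed point with rotation angle $\theta$. By (Q3) and Mostow rigidity they
are conjugate to $\tau$ and $\tau^5$. Hence $\pi/6=\theta=5\pi/6$, which is
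absurd.
\end{proof}

\paragraph{A bundle that does not split}
Here we combine two actions that are isotopically trivial but have no
invariant system in common, even up to isotopy.

\begin{proof}[End of the proof of Theorem~\ref{split:teo}]
Write $M=(S^1\times S^2)\#(S^1\times S^2)$ as $\partial(T\times D^2)$,
where $T$ is a pair of pants. Rotation of $D^2$ gives a circle action. One
of its fixed circles represents a primitive class $a\in H_1(M)\cong\Z^2$.
Every automorphism of $H_1(M)$ is induced by a diffeomorphism, so we can
choose $\varphi\in\Diff(M)$ with $|\det(a,\varphi_*a)|=9$. Let $\rho_2$ be
the action of the subgroup $\Z/2$ of the circle, and let $\rho_3$ be the
conjugate under $\varphi$ of the action of $\Z/3$. They define a map
$B(\Z/2)\vee B(\Z/3)\to B\Diff_0(M)$. The target is simply connected, so
the map extends to $B(\Z/6)$ and gives a bundle with trivial monodromy.

Suppose that the structure group reduces to the stabilizer of a system, and
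let $S$ be the resulting system in the fibre $M$ over the base point. Let
$p$ be $2$ or $3$. By Remark~\ref{relative:rem}, the restriction of the
bundle to $B(\Z/p)$ is isomorphic to the Borel bundle of an action
$\rho'_p$ preserving $S$, by an isomorphism that is the identity on $M$. By
Theorem~\ref{main:teo}(2), $\rho'_p$ is conjugate to $\rho_p$ by a
diffeomorphism isotopic to the identity. So $\rho'_2$ and $\rho'_3$ have
fixed circles in the classes $a$ and $\varphi_*a$.

The dual graph of $S$ is a figure-eight, a theta or a barbell, and its
first homology is $H_1(M)$. Since $\rho'_p$ acts trivially on homology, it
acts trivially on the graph. It therefore acts on each sphere of $S$ by
non-trivial rotations, and its fixed set meets each sphere in two points.
Intersection with the two spheres outside a maximal tree gives integral
coordinates on $H_1(M)$. The coordinates of $a$ and $\varphi_*a$ are then
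at most $2$ in absolute value. This gives $|\det(a,\varphi_*a)|\leqslant8$,
a contradiction.
\end{proof}

\section{3-manifolds with finite-dimensional moduli space}\label{dim:section}

We conclude by showing that the symmetries of $M$ are the only obstacle to
the finite dimensionality of $B\Diff(M)$.

\begin{proof}[Proof of Theorem~\ref{dim:teo}]
Suppose that $B\Diff(M)$ is homotopically finite-dimensional. By
Lemma~\ref{sullivan:lem}, applied to the trivial action, every $M$-bundle
over $B(\Z/p)$ is trivial, for every prime $p$. Any action of $\Z/p$
therefore preserves orientation, and by Theorem~\ref{main:teo}(2) it is
conjugate to the trivial action.

Conversely, suppose that $M$ has no non-trivial periodic diffeomorphism.
Then no non-trivial compact Lie group acts effectively on $M$. In particular
$M\not\cong S^1\times S^2$. Let $N$ be as in
Section~\ref{existence:section}, with $N=M$ if $M$ is irreducible, and put
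$\Lambda=\pi_0\N$. The mapping class group of a component of $N$ is finite
if the component is not Haken, and it has finite virtual cohomological
dimension otherwise~\cite{Mc}. By a theorem of Serre~\cite[VIII.11]{Br},
there is a finite-dimensional contractible $\Lambda$-CW complex $T$ with
finite stabilizers.

If $M$ is irreducible, the groups $K$ of Lemma~\ref{compact:lem} are
trivial. So $\Lambda$ is torsion-free, $\Diff_0(M)$ is contractible, and
$B\Diff(M)\simeq T/\Lambda$.

Otherwise $B\Diff(M)\simeq Z\hq(\G\times\N)$, because $Z\hq\N$ is weakly
contractible. This space has a regular $\Lambda$-covering $E$, with
$E/\Phi\simeq Z\hq(\G\times\N_\Phi)$ for $\Phi<\Lambda$. Let $\Phi$ be
finite, take $K$ as in Lemma~\ref{compact:lem}, and construct $W$ from a
$K$-invariant metric. By Proposition~\ref{round:prop} we have
$E/\Phi\simeq W\hq(\G\times K)$. By Lemma~\ref{proper:lem} and our
assumption on $M$, the group $L\times K$ acts freely and properly on $\D$.
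So $W_0\hq(\G\times K)$ is equivalent to the manifold $\D/(L\times K)$, and
each $W_k\hq(\G\times K)$ is equivalent to a finite covering of some of its
components. Hence $E/\Phi$ is equivalent to a complex whose dimension is
bounded independently of $\Phi$.

Finally, $B\Diff(M)\simeq(E\times T)/\Lambda$. The skeleta of $T$ build
this space in finitely many steps from spaces $D^j\times E/\Phi$, with
$j\leqslant\dim T$ and $\Phi$ finite. So it is equivalent to a
finite-dimensional complex.
\end{proof}

\end{document}
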